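\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\newtheorem{warning}[theorem]{Warning}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\ohat}{\hat{\mathfrak{o}}}
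\newcommand{\kbar}{\bar{k}}
\newcommand{\xbar}{\bar{x}}
\newcommand{\Bup}{\mathrm{B}}
\newcommand{\Picond}{\Pi_{\infty}^{\mathrm{cond}}}
\newcommand{\picond}{\pi_1^{\mathrm{cond}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Cts}{C}
\DeclareMathOperator{\val}{val}
\newcommand{\Seccond}{\Sec^{\mathrm{cond}}}
\newcommand{\Secsl}{\Sec^{\mathrm{sl}}}

\title{\Large Rational points and the condensed fundamental fiber sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a projective scheme over a totally real number field $k$. We prove that the fiber sequence of condensed homotopy types
\[
\Picond(X_{\kbar}) \to \Picond(X) \to \Bup\Gal(\kbar/k)
\]
splits if and only if $X$ has a rational point. More precisely, every splitting has an underlying rational point, which is natural in $X$. There is no hypothesis on the dimension, the singularities, or the fundamental group of $X$. It follows that a section of the ordinary \'etale fundamental group comes from a rational point exactly when it lifts to the condensed fundamental group. The proof has two parts. First, we use the Haar measure on the Galois group to show that a condensed section is supported on finitely many points of $X$. Second, we prove a section conjecture for the semilocalizations of $X$.
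\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Fix a number field $k$ with algebraic closure $\kbar$, and set $G := \Gal(\kbar/k)$. For a $k$-scheme $X$ of finite type, Haine, Holzschuh, and Wolf \cite{HHW} used the Galois category $\Gal(X)$ to identify the profinite \'etale homotopy type of $X_{\kbar}$ with the fiber of the map
\[
\widehat{\Pi}_{\infty}^{\text{\'et}}(X) \to \Bup G .
\]
A rational point splits this \emph{fundamental fiber sequence}, and the basic arithmetic question is whether splittings give back rational points. For smooth projective curves of genus at least $2$, this is Grothendieck's section conjecture \cite{Gro}. For general varieties the answer is no. Harpaz and Schlank \cite{HS} identified the obstruction coming from the \'etale homotopy type with the \'etale Brauer--Manin obstruction, which is insufficient \cite{Poo}.

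The Galois category has a finer classifying space, the \emph{condensed homotopy type} $\Picond(X)$ \cite{BGH,HHL}. It also fits into a fiber sequence \cite[Theorem 1.1]{HHL}:
\begin{equation}\label{eq:fiber}
\Picond(X_{\kbar}) \to \Picond(X) \to \Bup G .
\end{equation}
In this paper we show that over totally real fields, this refinement is a complete obstruction to rational points.

Write $\Seccond(X)$ for the set of conjugacy classes of splittings of the homomorphism of condensed groups $\picond(X) \to G$. A splitting of \eqref{eq:fiber} determines an element of $\Seccond(X)$.

\begin{theorem}[Corollary \ref{cor:main}]\label{intro:main}
Let $k$ be a totally real number field. For every projective $k$-scheme $X$, the map $X(k) \to \Seccond(X)$ has a retraction
\[
r_X \colon \Seccond(X) \to X(k) ,
\]
natural in $X$. In particular, \eqref{eq:fiber} splits if and only if $X(k) \neq \emptyset$.
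\end{theorem}

The retraction is compatible with the ordinary \'etale fundamental group $\pi_1(X)$.

\begin{corollary}[Corollary \ref{cor:lift}]\label{intro:lift}
For $k$ and $X$ as in Theorem \ref{intro:main}, a section of $\pi_1(X) \to G$ comes from a rational point if and only if it lifts to $\picond(X)$.
\end{corollary}

We deduce both statements from two theorems about an intermediate object.

\begin{notation}
For a finite set of points $T \subset X$, write $X_T$ for the intersection of all open subschemes containing $T$. Write $\Sec(X_T)$ for the set of conjugacy classes of sections of the profinite fundamental groupoid of $X_T$ over $\Bup G$. The set of \emph{semilocal sections} of $X$ is the filtered colimit
\[
\Secsl(X) := \operatorname*{colim}_{T \subset X \text{ finite}} \Sec(X_T) .
\]
\end{notation}

\begin{theorem}[finite support, Theorem \ref{thm:support}]\label{intro:support}
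Let $k$ be any number field and $X$ a $k$-scheme of finite type. There is a natural map $\Seccond(X) \to \Secsl(X)$, compatible with the maps from $X(k)$ and the maps to $\Sec(X)$.
\end{theorem}

\begin{theorem}[semilocal section conjecture, Theorem \ref{thm:semilocal}]\label{intro:semilocal}
Let $k$ be a totally real number field and $X$ a projective $k$-scheme. Then the map $X(k) \to \Secsl(X)$ is a bijection.
\end{theorem}

\begin{example}
Let $Y$ be a projective scheme over an arbitrary number field $K$. Its Weil restriction $X$ to $\QQ$ is projective, and $X(\QQ) = Y(K)$. Hence $Y(K) \neq \emptyset$ if and only if $\Picond(X) \to \Bup\Gal(\overline{\QQ}/\QQ)$ has a section.
\end{example}

\begin{warning}
We do not prove Grothendieck's section conjecture. For projective curves over totally real fields, Corollary \ref{intro:lift} reduces it to a lifting problem, which we leave open. We also do not know whether $r_X$ is injective.
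\end{warning}

\subsection{Proof overview}

The condensed homotopy type can be evaluated on any extremally disconnected profinite set. To prove Theorem \ref{intro:support}, we evaluate it on the Stone spaces of the Haar measure algebras of $G$ and $G \times G$. A condensed section then becomes a random loop in $\Gal(X)$, together with a random homotopy expressing its multiplicativity. Each of these involves a bounded number of points of $X$. Since $X$ is countable, with high probability all of those points lie in one finite set $T$. We obtain a map $G \to \pi_1(X_T)$ which is multiplicative on most pairs, and a majority vote corrects it to a continuous homomorphism. This is done in \S\ref{sec:support}.

In \S\ref{sec:line} we attach a rational point to a semilocal section of $\PP^1$. Such a section has a local point $x_v$ at every place $v$. We pull it back along a branched cover $C \to \PP^1$, where $C$ is a \emph{complete} curve in a Hilbert modular surface. The cover is chosen so that its fibers over the real $x_v$ are totally real, and its fibers over some prescribed $p$-adic $x_v$ parametrize degenerating abelian surfaces. Completeness makes the resulting Galois representation finitely ramified, so by potential modularity it comes from an abelian surface over a number field. A degenerating surface is determined by its Tate module. Hence the prescribed $x_v$ are all equal to one rational point.

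In \S\ref{sec:points} we use this result to assign a value in $k \cup \{\infty\}$ to every function on $X_T$. A sign computation at a real place shows that these values add and multiply correctly, so they define a point of $X$.

\subsection{Related work}

The condensed homotopy type was introduced in \cite{BGH} and developed in \cite{HHL}. The latter paper shows that $\picond(\mathbf{A}^1_{\mathbf{C}})$ is nontrivial, although for normal varieties the quasiseparated quotient of $\picond$ is the usual fundamental group. Theorem \ref{intro:main} shows that the part lost in this quotient carries arithmetic information.

When $T$ is the generic point of a curve, $\Sec(X_T)$ is the set of \emph{birational} sections. Koenigsmann \cite{Koe} proved that over $p$-adic fields these come from rational points. Over totally real fields, Stix \cite{Sti15} proved this under an integrality hypothesis on the local points; see also Hoshi \cite{Hos}. Steklov \cite{Ste} reduced the case of $\QQ$ to the finite ramification of representations built from the Legendre family. We avoid that difficulty by using a complete family. Theorem \ref{intro:semilocal} applies in particular to birational sections, but Theorem \ref{intro:main} needs the general case, because we have no control over $T$. The $p$-adic section conjecture has recently been announced \cite{OAI}. We do not use it; our $p$-adic inputs are \cite{Koe} and the valuative theorem of Pop and Stix \cite{PS}.

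Several techniques below come from elsewhere. Modularity was applied to descent problems by Helm--Voloch \cite{HV} and, for Hilbert modular varieties, by Baldi--Grossi \cite{BG}. Alp\"oge \cite{Alp} applied it to complete curves in Hilbert modular varieties. The use of Moret-Bailly's theorem to impose local conditions follows Taylor \cite{Tay02}. Lemma \ref{lem:tate} is a variant of Serre's isogeny theorem for Tate curves \cite[Chapter IV]{Ser68}. Lemma \ref{lem:vote} is the homomorphism test of Blum--Luby--Rubinfeld and Coppersmith \cite{BLR,BCLR}, stated for compact groups. The signs in \S\ref{sec:points} are in the spirit of Knebusch's signatures of semilocal rings \cite{Kne}.

\section{Background}

Throughout, $k$ is a number field and $G = \Gal(\kbar/k)$. We write $G_K$ for the absolute Galois group of a field $K$, and $\pi_1$ for the profinite \'etale fundamental group.

\subsection{Galois sections \& semilocalizations}

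\begin{notation}
Let $U$ be a noetherian $k$-scheme. A \emph{section} of $U$ consists of a geometric point $\bar{u}$ of $U_{\kbar}$ and a continuous splitting $t \colon G \to \pi_1(U,\bar{u})$. We write $\Sec(U)$ for the set of sections modulo conjugation by \'etale paths in $U_{\kbar}$. A point $x \in U(k)$ determines a section $s_x$.

For a finite \'etale cover $Y \to U$, the action of $G$ on $Y_{\bar{u}}$ through $t$ defines a finite \'etale $k$-scheme $t^*Y$. Applying this to the $\mu_2$-torsors of square roots of units gives a homomorphism
\[
\kappa_t \colon \Ocal(U)^{\times} \to k^{\times}/k^{\times 2} .
\]
On constants, $\kappa_t$ is the projection.
\end{notation}

\begin{recollection}\label{rec:neighborhoods}
A \emph{neighborhood} of $t$ is the connected finite \'etale cover attached to an open subgroup of $\pi_1(U,\bar{u})$ containing $t(G)$. Every neighborhood has a section lifting $t$. Suppose that $x \in U(k)$ and that every neighborhood has a rational point over $x$. These points form an inverse system of nonempty finite sets, so the cover attached to $t(G)$ has a rational point over $x$. This means that $t = s_x$. The argument is due to Nakamura and Tamagawa; see \cite[Chapter 4]{Sti13}.
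\end{recollection}

\begin{observation}
Let $X$ be of finite type over $k$ and $T \subset X$ a finite set. The points of $X_T$ are the generizations of points of $T$, so a morphism $f \colon X \to Y$ restricts to $X_T \to Y_{f(T)}$. Thus $\Secsl$ is a functor. Every finite \'etale cover of $X_T$ extends to an open neighborhood of $T$. If $X$ is projective, then $T$ lies in an affine open, and $X_T$ is the spectrum of a semilocal ring.
\end{observation}

\subsection{Condensed homotopy types \& Galois categories}

\begin{recollection}[{\cite[\S3]{HHL}}]\label{rec:condensed}
Let $X$ be a $k$-scheme of finite type and $S$ an extremally disconnected profinite set. The category $\Gal(X)(S)$ consists of the geometric morphisms $\xi \colon \mathrm{Sh}(S) \to X_{\text{\'et}}$ for which $\xi^*$ sends constructible sheaves of sets to finite locally constant sheaves. The condensed homotopy type is given by the classifying spaces
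\[
\Picond(X)(S) \simeq \Bup(\Gal(X)(S)) .
\]
A geometric point $\xbar$ gives a constant object of $\Gal(X)(S)$, and $\picond(X,\xbar)(S)$ is the fundamental group of this classifying space at $\xbar$. For $X = \Spec(k)$ it is the group $\Cts(S,G)$ of continuous maps.

An object $\xi$ has an underlying map $|\xi| \colon S \to X$, which is continuous for the constructible topology on $X$.
\end{recollection}

\begin{definition}
A \emph{condensed section} of $X$ consists of a geometric point $\xbar$ of $X_{\kbar}$ and a homomorphism of condensed groups $\sigma \colon G \to \picond(X,\xbar)$ splitting the projection to $G$. We write $\Seccond(X)$ for the set of condensed sections modulo conjugation by paths in $\Picond(X)(\ast)$ lying over the identity of $G$.
\end{definition}

Taking fundamental groups sends a homotopy class of splittings of \eqref{eq:fiber} to an element of $\Seccond(X)$.

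\begin{construction}[monodromy]\label{cons:monodromy}
Let $T \subset X$ be a finite set containing the image of $\xbar$. Write $\Gal_T(X)(S) \subset \Gal(X)(S)$ for the full subcategory of those $\xi$ with $|\xi|(S) \subset X_T$. Let $Y$ be a finite \'etale cover of an open neighborhood of $T$. The functor $\xi \mapsto \xi^*Y$ inverts every morphism of $\Gal_T(X)(S)$, as one checks on stalks. Hence a loop at $\xbar$ in $\Bup(\Gal_T(X)(S))$ gives an automorphism of the constant sheaf $Y_{\xbar}$ on $S$, naturally in $Y$. We obtain a \emph{monodromy} homomorphism
\[
\pi_1\big(\Bup(\Gal_T(X)(S)),\xbar\big) \to \Cts\big(S,\pi_1(X_T,\xbar)\big) ,
\]
natural in $S$, $T$, and $X$. The same construction with covers of all of $X$ gives the comparison map $\picond(X,\xbar) \to \pi_1(X,\xbar)$, and so a map $\Seccond(X) \to \Sec(X)$.
\end{construction}

\subsection{Abelian surfaces with real multiplication}

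\begin{notation}
Let $E := \QQ(\sqrt{5})$, with ring of integers $\oo$. Every nonzero ideal of $\oo$ has a totally positive generator, and every totally positive unit is a square. An \emph{$\oo$-surface} is an abelian scheme of relative dimension $2$, in characteristic $0$, with an action of $\oo$. Isomorphisms of $\oo$-surfaces are $\oo$-linear. The full Tate module $\mathrm{T}(A)$ of an $\oo$-surface over a field is free of rank $2$ over $\ohat$. We call an $\oo$-surface over a $p$-adic field \emph{degenerate} if it does not have potentially good reduction.
\end{notation}

\begin{recollection}[{\cite{Rib}}]\label{rec:tate}
Let $A$ be an $\oo$-surface over a $p$-adic field $K$ whose residue field has $N$ elements.

If $A$ has good reduction, there is an $a \in \oo$ such that Frobenius has characteristic polynomial $Z^2 - aZ + N$ on $\mathrm{T}_{\lambda}(A)$ for all primes $\lambda \nmid p$ of $\oo$. Both real conjugates of $a$ have absolute value at most $2\sqrt{N}$.

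If $A$ is degenerate, enlarge $K$ so that $A$ has split semistable reduction. The character group of the toric part is a nonzero $\oo$-module, so the reduction is totally toric. Rigid uniformization gives an $\oo$-linear isomorphism
\[
A^{\mathrm{an}} \cong (\mathbf{G}_m \otimes \oo)^{\mathrm{an}}/\oo\, q_A
\]
for some $q_A \in K^{\times} \otimes \oo$ whose valuation $\val(q_A) \in \oo$ is nonzero. There is an exact sequence of Galois modules
\begin{equation}\label{eq:tate}
0 \to \ohat(1) \to \mathrm{T}(A) \to \ohat \to 0 ,
\end{equation}
whose class is the image of $q_A$ in $\mathrm{H}^1(K,\ohat(1)) = \widehat{K^{\times}} \otimes \oo$. In particular, no $\mathrm{V}_{\lambda}(A)$ is a sum of two characters. Also, for almost all $\lambda$ some inertia element acts on $A[\lambda]$ by a nontrivial unipotent matrix.
\end{recollection}

\begin{recollection}[{\cite{Rap,Cha,Gor}}]\label{rec:hilbert}
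Let $M$ be the moduli space over $\QQ$ of $\oo$-surfaces $A$ with a principal $\oo$-linear polarization and an $\oo$-linear embedding $\mu_7 \otimes \oo \hookrightarrow A$. We use the following facts.
\begin{enumerate}
\item $M$ is a smooth geometrically connected surface carrying a universal $\oo$-surface. It is the complement of a finite set in a projective surface $M^*$.
\item $M$ is finite \'etale over the stack $\mathcal{M}$ of principally polarized $\oo$-surfaces. Two principal polarizations of an $\oo$-surface differ by a totally positive unit, hence by a square. So two geometric points of $M$ have isomorphic $\oo$-surfaces exactly when the pair lies in the image of $M \times_{\mathcal{M}} M$. This image is closed of dimension $2$ in $M \times M$.
\item An elliptic curve $D$ with an embedding of $\mu_7$ gives a point $D \otimes \oo$ of $M$. Taking Tate curves shows that $M(\RR) \neq \emptyset$, and that $M(K)$ has degenerate points for every $p$-adic field $K$.
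\item The degenerate points form an open subset of $M(K)$. Indeed, the complement is the preimage of the compact set of integral points on the coarse moduli scheme of principally polarized abelian surfaces.
\end{enumerate}
\end{recollection}

\begin{recollection}[potential modularity]\label{rec:modularity}
Let $F$ be a totally real number field and $\ell \geq 7$ a prime unramified in $F$. Let $V$ be a $2$-dimensional $\QQ_{\ell}$-representation of $G_F$ with cyclotomic determinant. Assume that:
\begin{enumerate}
\item $V$ is unramified almost everywhere, and crystalline with Hodge--Tate weights $0$ and $1$ at the places above $\ell$;
\item the residual image of $G_F$ contains $\mathrm{SL}_2(\FF_{\ell})$;
\item the inertia group at some place not dividing $\ell$ has infinite image.
\end{enumerate}
Then the following holds after replacing $F$ by a finite totally real extension. The traces of Frobenius at any cofinite set of unramified places generate a number field $E_0 \subset \QQ_{\ell}$. Moreover, there is an abelian variety $B_0$ over $F$ of dimension $[E_0 : \QQ]$, with an action of $E_0$ up to isogeny, such that $\mathrm{V}_{\ell}(B_0) \otimes_{E_0 \otimes \QQ_{\ell}} \QQ_{\ell} \cong V$.

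Indeed, over such an extension $V$ is attached to a Hilbert newform of parallel weight $2$ \cite[Theorem C and Lemma 1.4.3]{BLGGT}. By (3) and local-global compatibility \cite{Car,Tay89}, this form is special at a finite place, so it occurs in the Jacobian of a Shimura curve. Compare \cite{Tay02} and \cite[Corollary 1.1.2]{Sno}.
\end{recollection}

\section{Condensed sections have finite support}\label{sec:support}

This section proves Theorem \ref{intro:support}. Here $X$ is any $k$-scheme of finite type. We give $G$ and $G \times G$ their Haar probability measures.

\subsection{Approximate homomorphisms}

\begin{observation}\label{obs:half}
Two continuous homomorphisms from $G$ to a profinite group which agree on a set of measure greater than $1/2$ are equal. This is because a proper closed subgroup has measure at most $1/2$.
\end{observation}

\begin{lemma}\label{lem:vote}
Let $\Gamma$ be a second countable profinite group, $\varphi \colon G \to \Gamma$ a measurable map, and $\eta \leq 1/10$. Suppose that $\varphi(gh) = \varphi(g)\varphi(h)$ outside a subset of $G \times G$ of measure at most $\eta$. Then there is a continuous homomorphism $\psi \colon G \to \Gamma$ which agrees with $\varphi$ outside a set of measure at most $2\eta$.
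\end{lemma}

\begin{proof}
First assume that $\Gamma$ is finite. Fix $g \in G$, let $h$ and $h'$ be independent Haar random elements, and set $u := h^{-1}h'$. Both $(gh,u)$ and $(h,u)$ are Haar distributed. So with probability at least $1 - 2\eta$ we have $\varphi(gh') = \varphi(gh)\varphi(u)$ and $\varphi(h') = \varphi(h)\varphi(u)$, whence
\[
\varphi(gh)\varphi(h)^{-1} = \varphi(gh')\varphi(h')^{-1} .
\]
The probability that two independent samples agree is at most the probability of the most likely value. Thus $\varphi(gh)\varphi(h)^{-1}$ takes a single value $\psi(g)$ with probability at least $1 - 2\eta$.

Let $g, g' \in G$. Since $6\eta < 1$, some $h$ satisfies all three equations
\[
\psi(g) = \varphi(gg'h)\varphi(g'h)^{-1}, \quad \psi(g') = \varphi(g'h)\varphi(h)^{-1}, \quad \psi(gg') = \varphi(gg'h)\varphi(h)^{-1} .
\]
So $\psi$ is a homomorphism. Translation is continuous on $L^1(G)$, so the probability that $\varphi(gh) = \varphi(h)$ tends to $1$ as $g \to 1$. Hence $\psi$ is trivial near $1$, and therefore continuous. If $\varphi(g) \neq \psi(g)$, then $\varphi(gh) \neq \varphi(g)\varphi(h)$ with probability at least $1 - 2\eta$. By Fubini's theorem, the set of such $g$ has measure at most $\eta/(1-2\eta) \leq 2\eta$.

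In general, write $\Gamma$ as the limit of a sequence of finite quotients $\Gamma_n$. The homomorphisms $\psi_n \colon G \to \Gamma_n$ just constructed are compatible, by Observation \ref{obs:half}. The sets on which $\psi_n$ agrees with the image of $\varphi$ decrease with $n$ and have measure at least $1 - 2\eta$. So $\psi := \lim_n \psi_n$ has the required property.
\end{proof}

\subsection{Loops over probability spaces}

\begin{recollection}\label{rec:stone}
For a probability space $\Omega$, write $\widehat{\Omega}$ for the Stone space of the Boolean algebra of measurable sets modulo null sets. This algebra is complete, so $\widehat{\Omega}$ is extremally disconnected. A measurable subset $W \subset \Omega$ gives a clopen subset $\widehat{W} \subset \widehat{\Omega}$, and measure-preserving maps induce continuous maps of Stone spaces.

If $Z$ is a second countable profinite set, then $\Cts(\widehat{\Omega},Z)$ is naturally the set of measurable maps $\Omega \to Z$ modulo equality almost everywhere. For finite $Z$ this is Stone duality, and the general case follows by taking a countable limit.
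\end{recollection}

Since $k$ is countable, $X$ has countably many points and $X_T$ has countably many finite \'etale covers. So we may take for $Z$ either $X$ with its constructible topology or the group $\pi_1(X_T,\xbar)$.

\begin{lemma}\label{lem:tight}
Let $\xi_1,\dots,\xi_n$ be objects of $\Gal(X)(\widehat{\Omega})$, and let $\varepsilon > 0$. There exist a finite set $T \subset X$ and a subset $W \subset \Omega$ of measure greater than $1 - \varepsilon$ such that every $\xi_i$ restricts to an object of $\Gal_T(X)(\widehat{W})$.
\end{lemma}

\begin{proof}
The maps $|\xi_i|$ correspond to measurable maps from $\Omega$ to the countable set $X$. For large $T$, the set $W$ on which all of them take values in $T$ has measure greater than $1 - \varepsilon$. By the naturality in Recollection \ref{rec:stone}, each $|\xi_i|$ maps $\widehat{W}$ into $T$.
\end{proof}

\begin{definition}
Let $\gamma \in \picond(X,\xbar)(\widehat{\Omega})$. A measurable map $\varphi \colon \Omega \to \pi_1(X_T,\xbar)$ is a \emph{$(T,\varepsilon)$-model} of $\gamma$ if there is a subset $W \subset \Omega$ of measure greater than $1 - \varepsilon$ such that $\gamma|_{\widehat{W}}$ comes from a loop in $\Bup(\Gal_T(X)(\widehat{W}))$ with monodromy $\varphi|_W$.
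\end{definition}

\begin{observation}\label{obs:models}
Models are preserved by enlarging $T$, by pulling back along measure-preserving maps, and by pushing forward along morphisms of schemes. The product of $(T,\varepsilon)$-models of $\gamma$ and $\gamma'$ is a $(T,2\varepsilon)$-model of $\gamma\gamma'$.
\end{observation}

\begin{lemma}\label{lem:models}
Let $\gamma \in \picond(X,\xbar)(\widehat{\Omega})$.
\begin{enumerate}
\item For every $\varepsilon > 0$, the loop $\gamma$ has a $(T,\varepsilon)$-model for some $T$.
\item Let $\varphi$ be a $(T,\varepsilon)$-model and $\varphi'$ a $(T,\varepsilon')$-model of $\gamma$. After enlarging $T$, they agree outside a set of measure less than $\varepsilon + \varepsilon'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), represent $\gamma$ by a finite zigzag in $\Gal(X)(\widehat{\Omega})$, and apply Lemma \ref{lem:tight} to its objects. Define $\varphi$ by monodromy on $W$, and set $\varphi = 1$ elsewhere.

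For (2), let $W$ and $W'$ be the subsets attached to the two models. Their intersection $W''$ has measure greater than $1 - \varepsilon - \varepsilon'$. Over $\widehat{W''}$ we have two loops in $\Bup\Gal_T(X)$ which become homotopic in $\Bup\Gal(X)$. Fundamental groups of classifying spaces commute with filtered colimits of categories. So the loops are already homotopic once we adjoin finitely many objects to $\Gal_T(X)(\widehat{W''})$. By Lemma \ref{lem:tight}, those objects lie in $\Gal_T(X)$ after we enlarge $T$ and remove an arbitrarily small subset of $W''$. On what remains, the two monodromies agree.
\end{proof}

\subsection{From condensed sections to semilocal sections}

\begin{theorem}\label{thm:support}
There is a map $\Seccond(X) \to \Secsl(X)$, natural in $X$, which is compatible with the maps from $X(k)$ and the maps to $\Sec(X)$.
\end{theorem}

\begin{proof}
Let $(\xbar,\sigma)$ be a condensed section, and set $\varepsilon := 1/100$. The identity of $G$ defines an element $\tau \in \Cts(\widehat{G},G)$. Put
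\[
\gamma := \sigma(\tau) \in \picond(X,\xbar)(\widehat{G}) ,
\]
and choose a $(T,\varepsilon)$-model $\varphi$ of $\gamma$.

The multiplication $m$ and the projections $p_1, p_2$ are measure-preserving maps $G \times G \to G$, and $m^*\tau = p_1^*\tau \cdot p_2^*\tau$. Since $\sigma$ is a homomorphism of condensed groups, $m^*\gamma = p_1^*\gamma \cdot p_2^*\gamma$. This loop has the $(T,\varepsilon)$-model $\varphi(gh)$ and the $(T,2\varepsilon)$-model $\varphi(g)\varphi(h)$. By Lemma \ref{lem:models}, after enlarging $T$ they agree outside a set of measure less than $3\varepsilon$. Lemma \ref{lem:vote} now gives a continuous homomorphism
\[
\psi \colon G \to \pi_1(X_T,\xbar)
\]
which agrees with $\varphi$ outside a set of measure at most $6\varepsilon$.

Let $s \colon G \to \pi_1(X,\xbar)$ be the section induced by $\sigma$. By Construction \ref{cons:monodromy}, the image of $\varphi$ in $\pi_1(X,\xbar)$ agrees with $s$ outside a set of measure less than $\varepsilon$. By Observation \ref{obs:half}, $\psi$ lifts $s$. In particular, $\psi$ is a section of $X_T$.

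Let $\varphi'$ and $\psi'$ be other choices. After enlarging $T$, the models $\varphi$ and $\varphi'$ agree outside a set of measure less than $2\varepsilon$. Then $\psi$ and $\psi'$ agree outside a set of measure less than $14\varepsilon$, so they are equal. A path in $\Picond(X)(\ast)$ is a finite zigzag, so it lies in $\Gal_T(X)(\ast)$ for large $T$, and conjugation by it carries models to models. Thus the class of $\psi$ in $\Secsl(X)$ depends only on the class of $(\xbar,\sigma)$.

Naturality follows from Observation \ref{obs:models}. Compatibility with $X(k)$ is naturality for morphisms $\Spec(k) \to X$.
\end{proof}

\section{Semilocal sections of the projective line}\label{sec:line}

From now on $k$ is totally real. The goal of this section is the following.

\begin{theorem}\label{thm:line}
Let $T \subset \PP^1$ be a finite set and $t \in \Sec(\PP^1_T)$. There is a point $a \in \PP^1(k)$ such that
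\begin{equation}\label{eq:kummer}
\kappa_t(f) = f(a) \quad \text{in } k^{\times}/k^{\times 2}
\end{equation}
for every rational function $f$ which is a unit at all points of $T \cup \{a\}$.
\end{theorem}

We fix $T$ and $t$ until the end of the section.

\subsection{Local points}

\begin{construction}
Let $\widetilde{L}$ be the maximal algebraic extension of $k(\PP^1)$ unramified over $T$, so that its Galois group is $\pi_1(\PP^1_T)$. Let $L \subset \widetilde{L}$ be the fixed field of $t(G)$. Then $L \otimes_k \kbar = \widetilde{L}$.

Write $P$ for the normalization of $\PP^1$ in $L$. It is the limit of the smooth completions $Y$ of the neighborhoods of $t$. Each $Y$ is geometrically connected and has a section. Since $\widetilde{L}$ contains function fields of genus $2$, the $Y$ of genus at least $2$ are cofinal, and we only consider those.
\end{construction}

\begin{lemma}\label{lem:pullback}
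Let $C \to \PP^1$ be a finite morphism from a smooth projective curve, possibly disconnected, which is \'etale over $T$. Put $Z := t^*C$.
\begin{enumerate}
\item For every finite extension $F \supset k$, the map $\pi_1(P_F) \to G_F$ is an isomorphism.
\item There is a morphism $P \times_k Z \to C$ over $\PP^1$.
\item Let $K \supset k$ be a field, and let $x \in \PP^1(K)$ be a point outside the branch locus which lifts to $P(K)$. Then the fiber $C_x$ is isomorphic to $Z_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $P_F$ is normal and integral. Hence $\pi_1(P_F)$ is a quotient of the fundamental group of $P_F \times_{\PP^1} \PP^1_T$, which is $t(G_F)$. This proves (1).

By the definition of $L$, the schemes $P \times_{\PP^1} C$ and $P \times_k Z$ have the same generic fiber over $P$. So the second is the normalization of the first, which gives (2). Away from the branch locus, $P \times_{\PP^1} C$ is \'etale over $P$, hence already normal. This gives (3).
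\end{proof}

\begin{recollection}\label{rec:local}
Let $Y$ be a smooth projective geometrically connected curve of genus at least $2$ over a field $K$.
\begin{enumerate}
\item If $K = \RR$ and $\pi_1(Y) \to G_K$ splits, then $Y(K) \neq \emptyset$ \cite[\S16.1]{Sti13}.
\item If $K$ is $p$-adic, then the image of any splitting of $\pi_1(Y) \to G_K$ fixes a valuation on the function field of the universal cover which extends the $p$-adic valuation \cite{PS}. In particular, if a splitting exists, then $\overline{K}(Y)$ has a $G_K$-invariant valuation extending the $p$-adic one.
\item If $K$ is $p$-adic and $G_{K(Y)} \to G_K$ splits, then $Y(K) \neq \emptyset$ \cite{Koe}.
\end{enumerate}
\end{recollection}

\begin{proposition}\label{prop:local}
For every place $v$ of $k$, the set $P(k_v)$ is nonempty.
\end{proposition}

\begin{proof}
Put $K := k_v$. By compactness it is enough to show that every $Y(K)$ is nonempty. The section of $Y$ induces a section of $Y_K$, so for real $v$ this is Recollection \ref{rec:local}(1). Assume that $v$ is finite.

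The $G_K$-stable valuation rings of $\overline{K}(Y)$ extending the $p$-adic one form a closed subset of the compact space of subsets of $\overline{K}(Y)$. It is nonempty by Recollection \ref{rec:local}(2). Passing to the limit gives such a valuation on the field
\[
N := \bigcup_Y \overline{K}(Y) .
\]
This valuation has rank at most $2$. Let $w$ be its coarsening of rank $1$, which is again $G_K$-invariant. If $w$ is trivial on $\overline{K}$, then it defines a $G_K$-invariant closed point of every $Y_{\overline{K}}$, and we are done. So assume that $w$ restricts to the $p$-adic valuation.

We claim that the completion $N_w$ is algebraically closed. Since $\kbar$ is dense in $\overline{K}$, the field $\widetilde{L} = \bigcup_Y \kbar(Y)$ is dense in $N_w$. Let $g \in N_w[Z]$ be monic and irreducible of degree $n$. On each $\kbar(Y)$, the valuation $w$ is independent of the finitely many places over the closed points of $T$, because those are trivial on $\kbar$. By weak approximation, for some $Y$ there is a monic $g' \in \kbar(Y)[Z]$ of degree $n$ which is as close to $g$ as we like, and which reduces to $(Z-1)\cdots(Z-n)$ at each of those places. The splitting field of $g'$ is unramified over $T$, so $g'$ splits in $\widetilde{L}$. By Krasner's lemma, $g'$ is irreducible over $N_w$. Hence $n = 1$, as claimed.

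Put $N_0 := \bigcup_Y K(Y)$, so that $\Gal(N/N_0) = G_K$. Let $D \subset G_{N_0}$ be the decomposition group of an extension of $w$. It surjects onto $G_K$ because $w$ is invariant. The kernel is the absolute Galois group of $N_w$, which is trivial. So $D$ splits $G_{K(Y)} \to G_K$ for every $Y$, and Recollection \ref{rec:local}(3) applies.
\end{proof}

\begin{notation}
For each place $v$, choose a point of $P(k_v)$, and write $x_v \in \PP^1(k_v)$ for its image.
\end{notation}

\subsection{A complete family of abelian surfaces}

\begin{proposition}\label{prop:family}
Let $\Sigma$ be a finite set of places of $k$ containing the real places. There exist a smooth projective geometrically connected curve $C$ over $k$, a principally polarized $\oo$-surface $\Acal \to C$, a dense open $C^{\circ} \subset C$, and a finite morphism $\phi \colon C \to \PP^1$ with the following properties.
\begin{enumerate}
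\item $\phi$ is \'etale over $T$.
\item For $v \in \Sigma$, the fiber of $\phi$ over $x_v$ consists of $\deg(\phi)$ distinct points of $C^{\circ}(k_v)$. If $v$ is finite, then $\Acal$ is degenerate at each of them.
\item Let $c$ and $c'$ be points of $C$ with values in an algebraically closed extension of $k$. If $c \in C^{\circ}$ and $\Acal_c \cong \Acal_{c'}$, then $c = c'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Recollection \ref{rec:hilbert}. Embed $M^*_k$ in $\PP^n$. Let $Q \subset M_k \times M_k$ be the locus of pairs of distinct points with isomorphic $\oo$-surfaces; it has dimension at most $2$. The space of triples $(m,m',H)$, where $(m,m') \in Q$ and $H$ is a hyperplane containing $m$ and $m'$, has dimension at most $2 + (n-2) = n$. So a general hyperplane contains only finitely many pairs from $Q$. A general hyperplane also misses the finite set $M^* \smallsetminus M$, and by Bertini's theorem it cuts out a smooth geometrically connected curve.

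For real $v$ put $U_v := M(k_v)$, and for finite $v \in \Sigma$ let $U_v \subset M(k_v)$ be the set of degenerate points. Each $U_v$ is open and nonempty. The hyperplanes over $k_v$ which meet $M$ transversally at some point of $U_v$ form a nonempty open set. By weak approximation, there is a hyperplane $H$ over $k$ which lies in all of these open sets and is general in the sense above. Let $C := M^*_k \cap H$, and let $\Acal$ be the restriction of the universal $\oo$-surface. Define $C^{\circ}$ by removing the finitely many points which occur in a pair from $Q \cap (C \times C)$. Then (3) holds, and each $U_v \cap C^{\circ}(k_v)$ is open and nonempty.

By Moret-Bailly's theorem \cite{MB}, there is a closed point of $C^{\circ}$ whose base change to $k_v$ is a union of points of $U_v$, for every $v \in \Sigma$. Removing that point and repeating, we obtain a reduced divisor $D \subset C^{\circ}$ with the same property and with degree greater than twice the genus. The linear system of $D$ has no base points, so $D$ is the divisor of zeros of a morphism $\phi_0 \colon C \to \PP^1$. By the implicit function theorem, the fiber of $\phi_0$ over any sufficiently small element of $k_v$ has the properties listed in (2).

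Choose the coordinate on $\PP^1$ so that $\infty \notin T$ and $x_v \neq \infty$ for $v \in \Sigma$. Put $\phi := b^{-1}\phi_0$, where $b \in k^{\times}$ is sufficiently small at all $v \in \Sigma$. Then (2) holds. Since $0$ is not a branch point of $\phi_0$, condition (1) excludes only finitely many $b$.
\end{proof}

\begin{lemma}\label{lem:tate}
Let $A$ and $B$ be $\oo$-surfaces over a $p$-adic field $K$. If $A$ is degenerate and $\mathrm{T}(A) \cong \mathrm{T}(B)$ as $\ohat[G_K]$-modules, then $A_{\overline{K}} \cong B_{\overline{K}}$.
\end{lemma}

\begin{proof}
By the N\'eron--Ogg--Shafarevich criterion, $B$ is also degenerate. Enlarge $K$ so that both surfaces are uniformized as in Recollection \ref{rec:tate}. There is no nonzero equivariant map $\ohat(1) \to \ohat$, so the given isomorphism respects the sequences \eqref{eq:tate}. Hence $q_B = e \cdot q_A$ in $\widehat{K^{\times}} \otimes \oo$ for some $e \in \ohat^{\times}$. Taking valuations gives
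\[
e = \val(q_B)/\val(q_A) \in E \cap \ohat^{\times} = \oo^{\times} .
\]
Since $K^{\times}$ injects into its profinite completion, $\oo\, q_A = \oo\, q_B$.
\end{proof}

\subsection{Algebraization of the local points}

\begin{proposition}\label{prop:global}
Let $F$ be a totally real number field, and let $\Lambda$ be a free $\ohat$-module of rank $2$ with a continuous action of $G_F$ and cyclotomic determinant. Suppose that for every finite place $u$ there is an $\oo$-surface $A_u$ over $F_u$ with $\Lambda|_{G_{F_u}} \cong \mathrm{T}(A_u)$. Suppose also that almost all $A_u$ have good reduction, and that some $A_{u_0}$ is degenerate. Then, after replacing $F$ by a finite totally real extension, there is an $\oo$-surface $B$ over $F$ with $\mathrm{T}(B) \cong \Lambda$.
\end{proposition}

\begin{proof}
For a prime $\lambda$ of $\oo$, put $V_{\lambda} := \Lambda \otimes_{\ohat} E_{\lambda}$. At a place $u$ of good reduction, write $a_u \in \oo$ for the trace of Frobenius of $A_u$.

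We first find a prime $\lambda$ with large residual image. Choose a place $u_1$ of good reduction whose norm is a prime $p_1 \neq 5$. Then $d := a_{u_1}^2 - 4p_1$ is nonzero, because $\sqrt{p_1} \notin E$. By the Weil bound it is totally negative, so it is not a square in $E$. Hence there are infinitely many primes $\lambda$ of degree $1$ modulo which $d$ is not a square. For such a $\lambda$, of large residue characteristic $\ell$, Frobenius at $u_1$ preserves no line in $\Lambda/\lambda \cong \FF_{\ell}^2$. Moreover, inertia at $u_0$ supplies an element of order $\ell$. So the residual image contains $\mathrm{SL}_2(\FF_{\ell})$ \cite[Proposition 15]{Ser72}. We take $\ell \geq 7$ unramified in $F$, and so large that $A_u$ has good reduction for all $u \mid \ell$.

Recollection \ref{rec:modularity} now applies to $V_{\lambda}$. Enlarge $F$ as it requires; this preserves the hypotheses of the proposition. The field $E_0$ is generated by elements $a_u$, so it lies in $E \subset E_{\lambda}$. The isogeny class $B_0 \otimes_{E_0} E$ therefore contains an $\oo$-surface $B$, and $\mathrm{V}_{\lambda}(B) \cong V_{\lambda}$. It follows that $B$ is degenerate above $u_0$, and that its trace of Frobenius is $a_u$ for almost all $u$.

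Let $\lambda'$ be any prime of $\oo$. The representation $\mathrm{V}_{\lambda'}(B)$ is semisimple \cite{Fal}, and by Recollection \ref{rec:tate} it is not a sum of two characters. So it is irreducible. By the Chebotarev and Brauer--Nesbitt theorems, $V_{\lambda'} \cong \mathrm{V}_{\lambda'}(B)$.

For almost all $\lambda'$, the module $B[\lambda']$ is semisimple \cite{Fal,Zar}, and some element of $G_F$ acts on it by a nontrivial unipotent matrix. So it is irreducible. For these $\lambda'$, all stable lattices in $\mathrm{V}_{\lambda'}(B)$ are homothetic, and thus $\Lambda_{\lambda'} \cong \mathrm{T}_{\lambda'}(B)$. An $\oo$-linear isogeny adjusts the lattices at the finitely many remaining primes.
\end{proof}

\begin{proposition}\label{prop:rational}
There is a point $a \in \PP^1(k)$ such that $x_v = a$ for every finite place $v$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a finite set of places containing the real places and at least one finite place. It suffices to find a rational point equal to $x_v$ for all finite $v \in \Sigma$. Choose $C$, $\Acal$, and $\phi$ as in Proposition \ref{prop:family}, and let $\Spec(F)$ be a connected component of $t^*C$. By Lemma \ref{lem:pullback}(3), every real place of $k$ splits completely in $F$. So $F$ is totally real.

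By Lemma \ref{lem:pullback}(2) there is a morphism $P_F \to C$ over $\PP^1$. Pull back the Tate module of $\Acal$ along it. By Lemma \ref{lem:pullback}(1), the result is an $\ohat[G_F]$-module $\Lambda$. Its determinant is cyclotomic by the Weil pairing. For a place $u$ of $F$ over $v$, the chosen point of $P(k_v)$ gives a point of $P_F(F_u)$. Let $c_u \in C(F_u)$ be its image. Then
\[
\phi(c_u) = x_v \qquad \text{and} \qquad \Lambda|_{G_{F_u}} \cong \mathrm{T}(\Acal_{c_u}) .
\]

The family $\Acal$ extends to an abelian scheme over a \emph{proper} model of $C$ over some ring of $S$-integers. Hence $\Acal_{c_u}$ has good reduction for almost all $u$. Call $u$ \emph{marked} if it lies over a finite place in $\Sigma$. For marked $u$, the point $c_u$ lies in $C^{\circ}$ and $\Acal_{c_u}$ is degenerate. By Proposition \ref{prop:global}, after enlarging $F$ we have $\Lambda \cong \mathrm{T}(B)$ for an $\oo$-surface $B$ over $F$. By Lemma \ref{lem:tate},
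\[
\Acal_{c_u} \cong B \quad \text{over } \overline{F_u}
\]
for every marked $u$.

Let $u$ be marked, and let $\alpha$ be an abstract field automorphism of $\overline{F_u}$ over $F$. Then $\Acal_{\alpha(c_u)}$ is also isomorphic to $B$, so $\alpha(c_u) = c_u$ by Proposition \ref{prop:family}(3). Therefore $c_u \in C(F)$. A second application of (3) shows that the points $c_u \in C(F)$ are equal for all marked $u$. Let $a \in \PP^1(F)$ be their common image.

Let $v \in \Sigma$ be finite. Every place of $F$ over $v$ is marked, so every $k$-embedding $F \to \overline{k_v}$ sends $a$ to $x_v$. Hence $a \in \PP^1(k)$ and $a = x_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Take $a$ as in Proposition \ref{prop:rational}, and let $f$ be a unit at $T \cup \{a\}$. Apply Lemma \ref{lem:pullback}(3) to the double cover of $\PP^1$ obtained by adjoining $\sqrt{f}$. It shows that $\kappa_t(f)/f(a)$ is a square in $k_v$ for every finite $v$. So it is a square in $k$.
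\end{proof}

\begin{corollary}\label{cor:line}
Theorem \ref{thm:line} defines a map $\Secsl(\PP^1) \to \PP^1(k)$. It sends $s_a$ to $a$, and it commutes with every morphism $\PP^1 \to \PP^1$ over $k$.
\end{corollary}

\begin{proof}
Let $a \neq a'$ be rational points and $T'$ a finite set. There is a function $f$ which is a unit at $T' \cup \{a,a'\}$ and for which $f(a)/f(a')$ is not a square. So \eqref{eq:kummer} determines $a$, even if it is only required for functions which are units at some larger finite set. All assertions follow from this characterization.
\end{proof}

\section{Rational points from sections}\label{sec:points}

Let $X$ be a projective scheme over the totally real field $k$. We first show that a semilocal section of $X$ evaluates functions as a point would. We then deduce the results of the introduction.

\subsection{Values of functions}

Fix a finite set $T \subset X$ and a section $t \in \Sec(X_T)$. Write $X_T = \Spec(R)$. Also fix an embedding $k \subset \RR$.

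\begin{notation}
An element $f \in R$ defines a morphism $X_T \to \PP^1_{f(T)}$. Write
\[
t(f) \in k \cup \{\infty\}
\]
for the point attached to $f_*t$ by Corollary \ref{cor:line}. For $f \in R^{\times}$, write $\epsilon(f) \in \{\pm 1\}$ for the sign of $\kappa_t(f)$. Then $\epsilon$ is a homomorphism and $\epsilon(-1) = -1$.
\end{notation}

\begin{observation}\label{obs:signs}
Let $f \in R$. By Corollary \ref{cor:line}, we have $t(g(f)) = g(t(f))$ for every rational function $g$ in one variable which is regular at $f(T)$. If $f$ is a unit and $t(f) \neq 0,\infty$, then \eqref{eq:kummer} for the coordinate function shows that $\epsilon(f)$ is the sign of $t(f)$.

Since $R$ is semilocal, $f - c$ is a unit for all but finitely many $c \in \QQ$. For such $c$ we conclude:
\begin{enumerate}
\item If $t(f) \neq c,\infty$, then $\epsilon(f-c)$ is the sign of $t(f) - c$.
\item If $t(f) = \infty$, then $\epsilon(f-c)$ does not depend on $c$. Indeed, $(f-c)/(f-c')$ has value $1$.
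\end{enumerate}
\end{observation}

\begin{lemma}\label{lem:positive}
If $f$, $g$, and $f+g$ are units of $R$ and $\epsilon(f) = \epsilon(g) = 1$, then $\epsilon(f+g) = 1$.
\end{lemma}

\begin{proof}
Suppose that $\epsilon(f+g) = -1$, and put $h := f/(f+g)$. Then $\epsilon(h) = -1$. Since $h - 1 = -g/(f+g)$, we have $\epsilon(h-1) = 1$. By Observation \ref{obs:signs}(2), $t(h)$ is finite. By Observation \ref{obs:signs}(1), we have both $t(h) \leq 0$ and $t(h) \geq 1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:ring}
The set $R_t := \{ f \in R \mid t(f) \neq \infty \}$ is a $k$-subalgebra of $R$, and $f \mapsto t(f)$ is a $k$-algebra homomorphism $R_t \to k$.
\end{lemma}

\begin{proof}
Let $f, g \in R_t$, and let $c < t(f) + t(g)$ be a rational number such that $f + g - c$ is a unit. Write $c = c_1 + c_2$ with rational numbers $c_1 < t(f)$ and $c_2 < t(g)$ such that $f - c_1$ and $g - c_2$ are units. Lemma \ref{lem:positive} gives $\epsilon(f+g-c) = 1$. Applying this to $-f$ and $-g$ gives $\epsilon(f+g-c) = -1$ when $c > t(f) + t(g)$. By Observation \ref{obs:signs}, $t(f+g)$ is finite and equal to $t(f) + t(g)$.

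The same observation shows that $t(-)$ respects constants, scalar multiples, and squares. The identity $2fg = (f+g)^2 - f^2 - g^2$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:point}
There is a unique point $x \in X(k)$ such that $t(f) = f(x)$ for every function $f$ regular on an open neighborhood of $T \cup \{x\}$. The assignment $t \mapsto x$ defines a retraction $\Secsl(X) \to X(k)$, natural in $X$.
\end{proposition}

\begin{proof}
Embed $X$ in $\PP^n$, with coordinates $z_0,\dots,z_n$ none of which vanishes at a point of $T$. The ratios $z_i/z_j$ are units of $R$. Write $i \preccurlyeq j$ if $z_i/z_j \in R_t$. This relation is transitive by Lemma \ref{lem:ring}. It is total because $t(1/f) = 1/t(f)$ for units $f$. So there is an index $j$ with $z_i/z_j \in R_t$ for all $i$. The coordinate ring of the affine open $\{z_j \neq 0\} \subset X$ then maps to $R_t$. Composing with $R_t \to k$ gives a point $x \in X(k)$.

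Let $f$ be regular on an open $U \supset T \cup \{x\}$. By prime avoidance there is a form $h$, of some degree $e > 0$, which vanishes on $X \smallsetminus U$ and at no point of $T \cup \{x\}$. On $\{h \neq 0\}$ we can write $f = g/h^m$ with $g$ a form of degree $em$. The unit $h/z_j^e$ of $R$ has a finite nonzero value, so its inverse lies in $R_t$. Hence $f \in R_t$ and $t(f) = f(x)$.

Any finite subset of $X$ lies in an affine open, and functions on that open separate its rational points. So the stated property determines $x$, even after enlarging $T$. Naturality follows, as does the fact that $s_y$ is sent to $y$.
\end{proof}

\subsection{The semilocal section conjecture}

\begin{theorem}\label{thm:semilocal}
Let $k$ be a totally real number field and $X$ a projective $k$-scheme. Then the map $X(k) \to \Secsl(X)$ is a bijection.
\end{theorem}

\begin{proof}
The map is injective by Proposition \ref{prop:point}. Let $t \in \Sec(X_T)$, let $x \in X(k)$ be the associated point, and enlarge $T$ so that $x \in T$. We show that $t = s_x$.

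Let $Y \to X_T$ be a neighborhood of $t$, with section $t'$ lifting $t$. It extends to a finite \'etale cover $Y_U \to U$ of an open $U \supset T$. By Zariski's main theorem, $Y_U$ is a schematically dense open subscheme of a scheme $\overline{Y}$ finite over $X$. Since $Y_U$ is also closed in $\overline{Y} \times_X U$, these two schemes are equal. By going up, $Y = \overline{Y}_{T'}$, where $T' \subset \overline{Y}$ is the preimage of $T$.

The scheme $\overline{Y}$ is projective, so Proposition \ref{prop:point} attaches a point $y \in \overline{Y}(k)$ to $t'$. By naturality $y$ lies over $x$, and hence $y \in Y(k)$. Thus every neighborhood of $t$ has a rational point over $x$. By Recollection \ref{rec:neighborhoods}, $t = s_x$.
\end{proof}

\begin{corollary}\label{cor:main}
The map $X(k) \to \Seccond(X)$ has a natural retraction $r_X$, and the following are equivalent:
\begin{enumerate}
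\item $X$ has a rational point.
\item The map $\Picond(X) \to \Bup G$ has a section.
\item $\Seccond(X)$ is nonempty.
\end{enumerate}
\end{corollary}

\begin{proof}
Define $r_X$ as the map of Theorem \ref{thm:support} followed by the inverse of the bijection of Theorem \ref{thm:semilocal}. The implications $(1) \Rightarrow (2) \Rightarrow (3)$ hold by functoriality, and $r_X$ gives $(3) \Rightarrow (1)$.
\end{proof}

\begin{corollary}\label{cor:lift}
The image of $\sigma \in \Seccond(X)$ in $\Sec(X)$ is the section of the rational point $r_X(\sigma)$. In particular, $X(k)$ and $\Seccond(X)$ have the same image in $\Sec(X)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:support}, the map $\Seccond(X) \to \Sec(X)$ factors through $\Secsl(X)$. By Theorem \ref{thm:semilocal}, the image of $\sigma$ there is $s_{r_X(\sigma)}$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Alp} L. Alp\"oge, \emph{Modularity and effective Mordell I}, arXiv:2109.07917.

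\bibitem{BG} G. Baldi and G. Grossi, \emph{Finite descent obstruction for Hilbert modular varieties}, arXiv:1910.12303.

\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem{BGH} C. Barwick, S. Glasman, and P. J. Haine, \emph{Exodromy}, arXiv:1807.03281.

\bibitem{BCLR} M. Ben-Or, D. Coppersmith, M. Luby, and R. Rubinfeld, \emph{Non-abelian homomorphism testing, and distributions close to their self-convolutions}, Random Structures Algorithms 32 (2008).

\bibitem{BLR} M. Blum, M. Luby, and R. Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. 47 (1993).

\bibitem{Car} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem{Cha} C.-L. Chai, \emph{Arithmetic minimal compactification of the Hilbert--Blumenthal moduli spaces}, Ann. of Math. 131 (1990).

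\bibitem{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem{Gor} E. Z. Goren, \emph{Lectures on Hilbert modular varieties and modular forms}, CRM Monograph Series 14, 2002.

\bibitem{Gro} A. Grothendieck, \emph{Brief an G. Faltings}, in Geometric Galois actions 1, London Math. Soc. Lecture Note Ser. 242, 1997.

\bibitem{HHL} P. J. Haine, T. Holzschuh, M. Lara, C. Mair, L. Martini, and S. Wolf, \emph{The condensed homotopy type of a scheme}, with an appendix by B. Zavyalov, arXiv:2510.07443.

\bibitem{HHW} P. J. Haine, T. Holzschuh, and S. Wolf, \emph{The fundamental fiber sequence in \'etale homotopy theory}, arXiv preprint, September 2022.

\bibitem{HS} Y. Harpaz and T. M. Schlank, \emph{Homotopy obstructions to rational points}, in Torsors, \'etale homotopy and applications to rational points, London Math. Soc. Lecture Note Ser. 405, 2013.

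\bibitem{HV} D. Helm and J. F. Voloch, \emph{Finite descent obstruction on curves and modularity}, Bull. Lond. Math. Soc. 43 (2011).

\bibitem{Hos} Y. Hoshi, \emph{Conditional results on the birational section conjecture over small number fields}, in Automorphic forms and Galois representations 2, London Math. Soc. Lecture Note Ser. 415, 2014.

\bibitem{Kne} M. Knebusch, \emph{Real closures of commutative rings I}, J. Reine Angew. Math. 274/275 (1975).

\bibitem{Koe} J. Koenigsmann, \emph{On the `section conjecture' in anabelian geometry}, J. Reine Angew. Math. 588 (2005).

\bibitem{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem{OAI} OpenAI, \emph{The $p$-adic section conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{Poo} B. Poonen, \emph{Insufficiency of the Brauer--Manin obstruction applied to \'etale covers}, Ann. of Math. 171 (2010).

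\bibitem{PS} F. Pop and J. Stix, \emph{Arithmetic in the fundamental group of a $p$-adic curve. On the $p$-adic section conjecture for curves}, J. Reine Angew. Math. 725 (2017).

\bibitem{Rap} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).

\bibitem{Rib} K. A. Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. 98 (1976).

\bibitem{Ser68} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem{Ser72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).

\bibitem{Sno} A. Snowden, \emph{On two dimensional weight two odd representations of totally real fields}, arXiv:0905.4266.

\bibitem{Ste} B. Steklov, \emph{A $\mathrm{GL}_2$-characterization of the birational section conjecture over $\QQ$}, arXiv:2612.15698.

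\bibitem{Sti13} J. Stix, \emph{Rational points and arithmetic of fundamental groups}, Lecture Notes in Math. 2054, Springer, 2013.

\bibitem{Sti15} J. Stix, \emph{On the birational section conjecture with local conditions}, Invent. Math. 199 (2015).

\bibitem{Tay89} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).

\bibitem{Tay02} R. Taylor, \emph{Remarks on a conjecture of Fontaine and Mazur}, J. Inst. Math. Jussieu 1 (2002).

\bibitem{Zar} Yu. G. Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. 79 (1985).

\end{thebibliography}

\end{document}
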